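\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbf E}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cK{\mathcal K}
\def\lto{\rightsquigarrow}
\def\Ent{\operatorname{Ent}}

\begin{document}

\title{Classification of the scaling limits of symmetric random walks\\ in high-contrast ergodic environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The paper describes all annealed scaling limits of symmetric finite range random walks in a fixed stationary medium in $\Z^d$, $d\ge2$. No ellipticity is assumed, and the normalization is arbitrary. We prove that a process is such a limit if and only if it is self-similar with an index $H\le\frac12$ and is the coordinate of a reversible two-component Markov process $\Xi$ whose mutual information satisfies
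$I(\Xi(s);\Xi(t)\,|\,\Xi(0))\le dH\log\frac t{t-s}$.
The medium can be chosen ergodic and, for $d\ge3$, of nearest neighbour type. If the limit is continuous, the medium can be chosen so that the convergence holds in the path space. As an application, fractional Brownian motion of index $\alpha$ run in Brownian time is a scaling limit in $\Z^d$ exactly when $\alpha\ge1/d$.
\end{abstract}

\section*{Introduction}

This work is concerned with a symmetric random walk in a fixed, statistically homogeneous medium in $\Z^d$. The jumps have bounded range, but the transition probabilities may be arbitrarily small. We ask which processes can be observed at large times, and for $d\ge2$ we give a necessary and sufficient condition.

It has been known since the derivation of the double porosity model \cite{ADH} that high contrast produces memory. Piatnitski and Zhizhina \cite{PZ} found the probabilistic meaning of this effect. For a periodic walk with transition probabilities of orders $1$ and $\eps^2$, they showed that the diffusive limit becomes Markov once the coordinate is supplemented with a second, autonomous component. Such two-component limits were later obtained for random inclusions \cite{APZ} and for jumps in the continuum \cite{PZ2}. On the analytic side, Camar-Eddine and Seppecher \cite{CS} described all Mosco limits of diffusion energies in three dimensions. In these works the medium changes together with the scaling parameter.

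A fixed medium is more rigid, since it has to produce the same limit on all large scales at once. If it is ergodic and irreducible, the limit under diffusive scaling is a Brownian motion \cite{KV,DFGW}; see the surveys \cite{Bi,An}. When the contrast is unbounded this Brownian motion may vanish, and the true scaling is then subdiffusive. This regime has been studied through particular models, among them the one-dimensional walks of Kawazu and Kesten \cite{KK} and the multiscale media of Ben Arous and Owhadi \cite{BO}. The closest classification theorems we know of, those of Ben Arous, Cabezas, \v Cern\'y and Royfman \cite{BCCR} and of \v Cern\'y and Wassmer \cite{CW}, concern walks delayed by independent traps, whose limits are time changes of classical processes.

We show that the two-component structure of \cite{PZ} is present in every scaling limit. Apart from self-similarity, there is only one further restriction, and it bounds the amount of memory. In a given medium the whole state of the walker is its position. By time $t$ it has about $t^{dH}$ sites at its disposal, so it can store an amount $dH\log t$ of information. The main result, Theorem \ref{T1}, says that every self-similar process with $H\le\frac12$ whose memory fits into this budget does occur, the case of equality included. The statement is thus analogous to Krieger's generator theorem \cite{Kr}.

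In particular, every mixture of Brownian motions is the scaling limit of a walk in an ergodic medium, and so is Burdzy's iterated Brownian motion. The budget is a real restriction: for each $d\ge2$ there are continuous motions along one axis that can be produced in $\Z^{d+1}$ and not in $\Z^d$.

The necessity is proved with the entropy of the walk in a stationary environment, a tool used in \cite{BDKY}, and with a compactness argument in the spirit of Knight's prediction process \cite{Kn}. Most of the work goes into the sufficiency. We first replace the given Markov process by a finite reversible chain with the right number of states. The errors must not accumulate over a long range of time scales. To ensure this we combine the strong functional representation lemma of Li and El Gamal \cite{LE} with a comparison of Dirichlet forms modelled on Mosco convergence \cite{Mo}. The states of the chain are then encoded in the low digits of the position. Finally the chains are realized by nested high-contrast cells. Thin conducting channels were used to create non-local interactions in \cite{CS}, hierarchical ergodic conductances appear in \cite{BBT}, and our way of joining ranges of scales is akin to the splicing of measures in \cite{KSS}.

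All limits in this paper are annealed, and the media we construct have long-range correlations. The necessity holds in every dimension. We make no claim about sufficiency for $d=1$, or for $d=2$ with nearest neighbour jumps only.

\section{Problem setup}

An \emph{environment} is a random matrix $p=\{p(x,y),\ x,y\in\Z^d\}$ such that
$$
p(x,y)=p(y,x)\ge0,\qquad \sum_{y}p(x,y)=1,
$$
which has the following properties.
\begin{itemize}
\item[--] {\it Stationarity.} The law $\mathbb P$ of $p$ is invariant under the shifts $\theta_x$, $x\in\Z^d$.
\item[--] {\it Finite range.} For some constant $c_1$ we have $p(x,y)=0$ whenever $|x-y|>c_1$.
\end{itemize}
We denote by $X(n)$ the walk with transition matrix $p$ and $X(0)=0$. Its law is always averaged over $\mathbb P$ unless we condition on $p$ explicitly.

A process $Z(t)$, $t\ge0$, in $\R^d$ is called \emph{admissible} if it is continuous in probability, $Z(0)=0$, and $\Pr(Z(t)\ne0)>0$ for all $t>0$. It is \emph{self-similar with index $H$} if $Z(c\,\cdot)$ and $c^HZ$ have the same law for every $c>0$.

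\begin{definition}
An admissible process $Z$ is a \emph{scaling limit in $\Z^d$} if there are an environment and a positive measurable function $a(\lambda)\to\infty$ such that
\begin{equation}\label{lim}
\frac{X([\lambda t])}{a(\lambda)}\ \longrightarrow\ Z(t)\qquad\text{as }\lambda\to\infty
\end{equation}
in the sense of finite dimensional distributions.
\end{definition}

Here the environment does not depend on $\lambda$, and no subsequence is taken.

\begin{definition}
A \emph{Markov extension} of $Z$ is a process $\Xi(t)=(Z(t),k(t))$, $t\ge0$, with $k(t)$ in a Polish space $\cK$, such that:
\begin{itemize}
\item[--] $k$ is stationary, and the conditional law of $(Z(s+t)-Z(s),k(s+t))$ given $\{\Xi(u),\,u\le s\}$ depends only on $t$ and $k(s)$;
\item[--] $(k(0),k(t),Z(t))$ and $(k(t),k(0),-Z(t))$ have the same law (reversibility).
\end{itemize}
\end{definition}

The limit process of \cite{PZ}, started in equilibrium, is an example with finite $\cK$. We measure the memory of an extension by the conditional mutual information
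$$
J(s,t)=I\big(\Xi(s);\Xi(t)\,\big|\,k(0)\big),\qquad 0<s<t.
$$
This is the mean relative entropy of the conditional law of $(\Xi(s),\Xi(t))$ given $k(0)$ with respect to the product of its marginals. Logarithms are natural, and $\Ent$ denotes Shannon entropy.

\begin{theorem}\label{T1}
Let $d\ge2$, and let $Z$ be admissible. The following are equivalent.
\begin{itemize}
\item[a)] $Z$ is a scaling limit in $\Z^d$.
\item[b)] $Z$ is self-similar with an index $H\in(0,\frac12]$ and has a Markov extension such that
\begin{equation}\label{info}
J(s,t)\le dH\log\frac t{t-s}\qquad\text{for all }0<s<t.
\end{equation}
\end{itemize}
If b) holds, the environment can be chosen so that all of the following are true.
\begin{itemize}
\item[--] It is ergodic, and $p(x,y)>0$ for all nearest neighbours $x,y$.
\item[--] $p(x,y)=0$ for $|x-y|_1>1$ if $d\ge3$, and for $|x-y|_1>3$ if $d=2$.
\item[--] $a(\lambda)=\lambda^H$ if $H<\frac12$.
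\item[--] If $Z$ has continuous paths, then \eqref{lim} holds in law in $D[0,\infty)$.
\end{itemize}
\end{theorem}

\begin{remark}\label{R1}
For a Brownian motion $W$ in $\R^n$ one has $I(W(s);W(t))=\frac n2\log\frac t{t-s}$. Thus the Brownian motion in $\R^d$ gives equality in \eqref{info}. In general, \eqref{info} says that $\Xi$ produces information no faster than a Brownian motion of dimension $2dH$.
\end{remark}

\section{Existence of the Markov extension}\label{sec2}

In this section we prove that a) implies b). We use the fact that Markov extensions survive a passage to the limit.

\begin{proposition}\label{P1}
Let $Z_n\to Z$ in finite dimensional distributions, and let $Z$ be continuous in probability. Suppose that the $Z_n$ have Markov extensions with $\limsup_nJ_n(s,t)\le h\log\frac t{t-s}$ for all $0<s<t$. Then $Z$ has a Markov extension with $J(s,t)\le h\log\frac t{t-s}$.
\end{proposition}

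This proposition, like the two later ones, is proved in the Appendix.

\begin{proof}[Proof of Theorem \ref{T1}, a)$\Rightarrow$b)]
Let $N(t)$ be an independent Poisson process of rate one, $\widehat X(t)=X(N(t))$ and $\omega(t)=\theta_{\widehat X(t)}p$. By symmetry and stationarity the operators
$$
T_\xi f(p)=\sum_xp(0,x)e^{i\xi\cdot x}f(\theta_xp),\qquad\xi\in\R^d,
$$
are self-adjoint contractions in $L^2(\mathbb P)$. Hence $\omega$ is stationary, $X$ and $\widehat X$ have stationary increments, and $(\widehat X,\omega)$ is a Markov extension of $\widehat X$. With $t_j=s_1+\dots+s_j$,
\begin{equation}\label{char}
\E\prod_{j=1}^ne^{i\xi_j\cdot(\widehat X(t_j)-\widehat X(t_{j-1}))}
=\big\langle 1,e^{-s_1(I-T_{\xi_1})}\cdots e^{-s_n(I-T_{\xi_n})}1\big\rangle .
\end{equation}

Step 1. The variable $X([c\lambda])$ has a non-zero limit in law under each of the normalizations $a(\lambda)$ and $a(c\lambda)$. Therefore $a(c\lambda)/a(\lambda)$ has a positive finite limit. So $a$ is regularly varying with some index $H$, and $Z$ is self-similar with this index; this is Lamperti's argument \cite{La}. Continuity of $Z$ at zero gives $H>0$.

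The family $X(n)/a(n)$ is tight, $\max_{1\le n\le\lambda^{2/3}}a(n)=o(a(\lambda))$, and $|N(\lambda t)-[\lambda t]|\le\lambda^{2/3}$ with probability tending to one. By stationarity of the increments, \eqref{lim} also holds for $\widehat X(\lambda t)$. Jensen's inequality in \eqref{char} gives $\E e^{i\xi\cdot\widehat X(t)}\ge e^{-tc_1^2|\xi|^2/2}$. Thus $\widehat X(t)/\sqrt t$ is tight, and $H\le\frac12$.

Step 2. Let $S(t)$ be the conditional entropy of $\widehat X(t)$ given $p$. It does not exceed the unconditional entropy. Comparing with the probability on $\Z^d$ proportional to $(1+|x|/a(t))^{-d-1}$, we obtain for large $t$
$$
S(t)\le d\log a(t)+C+(d+1)\,\E\log\big(1+|\widehat X(t)|/a(t)\big).
$$
The last logarithm, divided by $\log t$, tends to zero in probability. It is bounded in $L^2$ because $|\widehat X(t)|\le c_1N(t)$. Consequently
\begin{equation}\label{ent}
S(t)\le(dH+o(1))\log t .
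\end{equation}
By the Markov property and the stationarity of $\omega$,
$$
I\big(\widehat X(s);\widehat X(t)\,|\,p\big)=S(t)-S(t-s).
$$

Step 3. Let $\log\lambda$ be independent of everything else and uniform on $[0,n]$. Put $Z_n(t)=\widehat X(\lambda t)/a(\lambda)$ and $k_n(t)=(\omega(\lambda t),\lambda)$. This is a Markov extension, $Z_n\to Z$, and
$$
J_n(s,t)=\frac1n\int_0^n\big(S(e^ut)-S(e^u(t-s))\big)\,du\le\frac1n\int_{n+\log(t-s)}^{n+\log t}S(e^u)\,du .
$$
By \eqref{ent} the upper limit of the right-hand side is at most $dH\log\frac t{t-s}$. Proposition \ref{P1} now yields b).
\end{proof}

\section{Approximation by finite chains}\label{sec3}

In this section and the next one, $Z$ satisfies b).

A \emph{network} $\cN=(V,c,m,\phi)$ consists of a finite set $V$, symmetric conductances $c(v,w)\ge0$, a probability $m$ on $V$ (the mass) and a map $\phi:V\to\R^d$ (the position). Its energy is
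$$
\cE(u)=\sum_{\{v,w\}}c(v,w)|u(v)-u(w)|^2 .
$$
The associated chain $v(s)$ starts from $m$ and jumps from $v$ to $w$ at rate $c(v,w)/m(v)$. A vertex of zero mass is left instantly, with probabilities proportional to $c(v,\cdot)$. The \emph{process of the network} is $Y(s)=\phi(v(s))-\phi(v(0))$. If the network is random, the law of $Y$ is averaged over it. The process $r^{-1}Y(t\,\cdot)$ corresponds to the rescaled network $(V,tc,m,\phi/r)$. Observing the chain only on the support of $m$ gives the \emph{reduced} network, which has the same process and no larger jump rates.

We write $Y_j\lto Z$ if two conditions hold.
\begin{itemize}
\item[--] $(Y_j(\sigma_1),\dots,Y_j(\sigma_n))$ converges in law to $(Z(\sigma_1),\dots,Z(\sigma_n))$ whenever $\sigma_0=0$ and the gaps $\sigma_i-\sigma_{i-1}$ are independent exponential variables, with arbitrary rates, independent of the processes.
\item[--] In the case when $Z$ has continuous paths, the sequence $Y_j$ is $C$-tight:
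$$
\lim_{\delta\to0}\limsup_j\Pr\Big(\sup_{s\le S}\ \operatorname*{osc}_{[s,s+\delta]}Y_j>\eps\Big)=0\qquad\text{for all }S,\eps>0.
$$
The oscillation takes into account all visited vertices, including those of zero mass.
\end{itemize}
This convergence is determined by the expectations of countably many bounded functionals, since rational rates and rational $S,\eps,\delta$ suffice. It is preserved by reduction, by changes on events of vanishing probability, and by perturbations that tend to zero locally uniformly in probability. It is also preserved when time and space are rescaled by factors tending to one in probability.

The next statement allows us to move the mass of a network. Its hypotheses involve only energies, so the errors do not grow with the number of jumps.

\begin{proposition}\label{P2}
Let $\cN_j$ and $\cN_j'$ be random networks and let $\eta_j\to0$; we omit the index $j$. Suppose that we are given a surjection $\iota:V'\to V$ with $\phi'=\phi\circ\iota$, a linear operator $\Pi$ such that $\Pi u'(v)$ is a weighted average of $u'$ over $\iota^{-1}(v)$, and a coupling $\gamma$ of $m$ and $m'$. Put $\Delta(u,u')=\int|u(v)-u'(v')|^2d\gamma$. Assume that, for functions with values in the complex unit disc,
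\begin{align}
&\cE(\Pi u')\le(1+\eta)\cE'(u'),\qquad \Delta(\Pi u',u')\le\eta(1+\cE'(u'))\qquad\text{for all }u',\label{C1}\\
&\E\big[(\cE'(u\circ\iota)-\cE(u))_+\,\big|\,\cN\big]\le\eta(1+\cE(u))\qquad\text{for all $u$ depending only on }\cN,\label{C2}\\
&\E\int1\wedge|\phi(v)-\phi'(v')|\,d\gamma\le\eta .\label{C3}
\end{align}
Then $Y_j\lto Z$ implies $Y_j'\lto Z$.
\end{proposition}

A \emph{block of span $R$} is a network with positive masses, total jump rates at most $A$, and $|\phi|\le AR^H$. The constant $A$ will change a bounded number of times and depends only on $d$. The \emph{profile} of a block is the process $t^{-H}Y(t\,\cdot)$, where $\log t$ is independent of $Y$ and uniform on $[0,\log R]$.

The \emph{stack} of blocks $\cN_0,\dots,\cN_{n-1}$ of a common span $R\ge2^{1/H}$ is the product of their chains, the $i$-th one being slowed down by the factor $R^{i}$. Its position is $\sum_iR^{iH}\phi_i(v_i)$. It is a block of span $R^n$, with $2A$ in place of $A$.

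\begin{lemma}\label{L1}
The profile of a stack and the profile of a uniformly chosen layer $\cN_i$ can be coupled so that their difference tends to zero, locally uniformly in probability, as $R\to\infty$. This is uniform in $n$ and in the blocks.
\end{lemma}

\begin{proof}
Write $t=R^iu$ with $1\le u<R$. Then $i$ and $\log u$ are independent and uniform, and the contribution of the $i$-th layer is its profile. The lower layers contribute at most $4AR^{iH}t^{-H}=4Au^{-H}$. The higher layers make a jump before time $St$ with probability at most $2ASu/R$. Both $1/u$ and $u/R$ tend to zero in probability.
\end{proof}

We will use the following result; see \cite[Theorem 1]{LE} and the discrete form of the construction given there.

\medskip\noindent
{\bf Theorem} \cite{LE}. {\sl Let $\mu$ be a probability on a finite product $V_1\times V_2$, with marginals $\mu_1,\mu_2$ and mutual information $I$. Let $e_x$, $x\in V_1$, be independent standard exponential variables, and let $g(y)$ be the minimizer of $e_x/\mu(x|y)$ over $x$. Then $\Pr(g(y)=x)=\mu(x|y)$, and the image $g_*\mu_2$ satisfies $\E\Ent(g_*\mu_2)\le I+\log(I+1)+4$.}

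\begin{theorem}\label{T2}
There are integers $\ell_n\to\infty$ and symmetric jump rates $q_n$ on $\{0,\dots,\ell_n-1\}^d$, with $\sum_{z'}q_n(z,z')\le2$, having the following property. Let $Y_n$ be the displacement of the corresponding chain started from the uniform distribution, and let $\log\rho$ be independent and uniform on $[0,\log\ell_n]$. Then $\rho^{-1}Y_n(\rho^{1/H}\,\cdot)\lto Z$.
\end{theorem}

\begin{proof}
All objects below depend on an integer $T$, and convergence refers to $T\to\infty$. Put $R=Te^{\sqrt{\log T}}$. If $\log t$ is uniform on $[0,\log R]$, then
\begin{equation}\label{range}
(\log T)^2\le t\le T/\log T
\end{equation}
with probability tending to one. In Steps 1 and 2 we condition on this event.

\medskip
Step 1. {\it Localization.} Let $P$ be the transition kernel of $\Xi$ over unit time. Given $k(0)=o$, let $\mu^o$ be the law of $(x,y)=(\Xi(T),\Xi(T+1))$. By \eqref{info}, the mean of its mutual information is at most $dH\log(T+1)$.

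Consider the chain on two copies of $\R^d\times\cK$ that moves from $x$ in the first copy according to $\mu^o(dy|x)=P(x,dy)$, and from $y$ in the second copy according to $\mu^o(dx|y)$. We start it from either marginal of $\mu^o$. Before each step of the second kind, the pair $(o,y)$ has the law of $(k(0),\Xi(T+1))$. By reversibility, the process
$$
\big(Z(T+1-s)-Z(T+1),\ k(T+1-s)\big),\qquad 0\le s\le T+1,
$$
has the same law as $\Xi$. Therefore the mean relative entropy of $\mu^o(dx|y)$ with respect to $P(y,dx)$ equals $J(1,T+1)$, which is at most $dH/T$.

If all steps were made according to $P$, the displacements of the coordinate, averaged over $o$, would have the law of $(Z(1),Z(2),\dots)$. By the chain rule and Pinsker's inequality, the law of the first $n$ displacements of our chain is within $\sqrt{ndH/T}$ of this law in total variation.

Next we make the chain finite. For almost every $o$ the measure $\mu^o$ has a density with respect to the product of its marginals. Take a finite partition of $\R^d\times\cK$, independent of $o$, and average the density over products of cells. This does not change the marginals. By martingale convergence we can choose the partition so that:
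\begin{itemize}
\item[--] the mean $L^1$ error in the density is at most $1/T$;
\item[--] the projection on $\R^d$ of every cell but one has diameter at most one;
\item[--] the remaining cell has mean mass at most $1/T$ under both marginals.
\end{itemize}
The averaging changes the law of $n$ steps by at most $n/T$, and after it the sequence of visited cells is a Markov chain.

Let $\mu$ be the law of the pair of cells under $\mu^o$, and let $V_1,V_2$ be the supports of its marginals $\mu_1,\mu_2$. Define a random network $\cN$ on $V=V_1\sqcup V_2$ by
$$
c(x,y)=\tfrac12\mu(x,y),\qquad m=\tfrac12\mu_1\oplus\tfrac12\mu_2 .
$$
The position of a cell is any fixed point of its projection. This network jumps at rate one. With probability tending to one, its first $T/\sqrt{\log T}$ displacements can be coupled with $Z(1),Z(2),\dots$ up to an error $2$. By self-similarity, $t^{-H}Z(N(t\,\cdot))$ has the law of $Z(N(t\,\cdot)/t)$. In view of \eqref{range} we conclude that $t^{-H}Y(t\,\cdot)\lto Z$.

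\medskip
Step 2. {\it Reduction of the entropy.} Apply the theorem of \cite{LE} to $\mu$, and put $\eps=1/\log T$. To form $\cN'$, keep all conductances of $\cN$ and add a vertex $x^*$ at the position $\phi(x)$ for every $x\in V_1$. Join each $y\in V_2$ to $g(y)^*$ by the conductance $\eps\mu_2(y)$. The old vertices get zero mass, and $m'(x^*)=g_*\mu_2(x)$.

Let $\iota$ be the identity on $V$ and $\iota(x^*)=x$. Let $\Pi$ be the restriction to $V$. To define $\gamma$, sample $(x,y)$ from $\mu$, take $v=x$ or $v=y$ with equal probabilities, and take $v'=g(y)^*$. Before rescaling we have
$$
\cE(\Pi u')\le\cE'(u'),\qquad\Delta(\Pi u',u')\le\frac2\eps\,\cE'(u').
$$
Moreover, $\cE'(u\circ\iota)-\cE(u)$ is non-negative and has mean $2\eps\,\cE(u)$ with respect to $g$. After rescaling, the factor $2/\eps$ becomes $2/(\eps t)\le2/\log T$. This gives \eqref{C1} and \eqref{C2}. Both $(x,y)$ and $(g(y),y)$ have the law $\mu$, and the length of one jump of $\cN$ is tight. After division by $t^H$ this gives \eqref{C3}. Hence $t^{-H}Y'(t\,\cdot)\lto Z$.

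Reduce $\cN'$ and project its positions radially on the ball of radius $R^H$. The projection does not increase oscillations. It affects a set of mean mass at most $\Pr(|Z(T)|>R^H-1)+1/T$, which tends to zero. We obtain a random block of span $R$ whose profile converges to $Z$ and whose number of vertices is bounded in terms of $T$. Passing to cells does not increase the mutual information. So, for large $T$,
\begin{equation}\label{slack}
\E\Ent(m')\le dH\log(T+1)+\log\big(1+dH\log(T+1)\big)+4<dH\log R .
\end{equation}

\medskip
Step 3. {\it Equal masses.} Fix $T$, and choose $h_1<h_2<dH$ with $\E\Ent(m')<h_1\log R$. Take independent copies of the block from Step 2. By the law of large numbers we can fix a realization such that, for all large $n$, the first $n$ copies have two properties. Their total entropy is less than $h_1n\log R$. The average of their profiles is within $1/T$ of the profile from Step 2 on the first $T$ functionals determining $\lto$.

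Now let $\cN$ be the stack of these $n$ blocks; its span is $R_1=R^n$. By Lemma \ref{L1} its profile converges to $Z$. Under $m$, the variable $-\log m(v)$ is a sum of $n$ independent terms whose variances are bounded in terms of $T$. By Chebyshev's inequality we may take $n$ so large that
$$
m(G)\ge1-1/T,\qquad b^d\ge T|G|,\qquad\text{where}\quad G=\{v:m(v)\ge R_1^{-h_2}\},\quad b=[R_1^H/2].
$$
Let $\mathcal B=\{0,\dots,b-1\}^d$. Choose $\psi:\mathcal B\to V$ taking each value $v\in G$ at least $[b^dm(v)]$ times. The image of the uniform distribution is within $2/T$ of $m$ in total variation.

Remove the mass from $V$. For each $s\in\mathcal B$ add a vertex of mass $b^{-d}$ at the position $\phi(\psi(s))$, joined to $\psi(s)$ by the conductance $b^{-d}$. We apply Proposition \ref{P2} with $\iota$ equal to $\psi$ on $\mathcal B$ and to the identity on $V$, with the restriction $\Pi$, and with a coupling under which $v=\psi(s)$ outside an event of probability $2/T$. After rescaling,
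$$
\cE(\Pi u')\le\cE'(u'),\qquad\Delta(\Pi u',u')\le\cE'(u')/t+8/T,\qquad\cE'(u\circ\iota)=\cE(u),
$$
and $t\to\infty$ in probability. Reduction thus gives a block of span $R_1$ on $\mathcal B$, with uniform mass and jump rates at most one, whose profile converges to $Z$. We denote its position map again by $\phi$.

\medskip
Step 4. {\it Encoding the state in the position.} For $i\ge0$ and $s\in\mathcal B$, let $\Psi_i(s)$ be a point of $b^is+b^{i+1}\Z^d$ nearest to $R_1^{iH}\phi(s)$. Put $\phi_i=R_1^{-iH}\Psi_i$, so that $|\phi_i-\phi|\le\sqrt d\,b\,2^{-i}$. Choose $n'\ge T$ so large that this bound is below $1/T$ for all but a fraction $1/T$ of the indices $i<n'$.

Stack $n'$ copies of the block from Step 3, using $\phi_i$ in the $i$-th layer. The span is $R_2=R_1^{n'}$, the rates are symmetric with sum at most two, and the profile converges to $Z$ by Lemma \ref{L1}. The position of $\mathbf s=(s_0,\dots,s_{n'-1})$ is $\Psi(\mathbf s)=\sum_i\Psi_i(s_i)$. If $i$ is the first index at which $\mathbf s$ and $\mathbf s'$ differ, then
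$$
\Psi(\mathbf s)-\Psi(\mathbf s')\equiv b^i(s_i-s_i')\not\equiv0\pmod{b^{i+1}}.
$$
So $\Psi$ is a bijection onto $(\Z/b^{n'}\Z)^d$, and the translates of its image by $b^{n'}\Z^d$ form a partition of $\Z^d$. Each translate has diameter $O(R_2^H)$.

Let $\ell=[n'R_2^H]$. Put a copy of the stack on every translate contained in $\{0,\dots,\ell-1\}^d$, and give zero rates to the other sites of this cube. The proportion of the latter is $O(1/n')$. Since $\log\ell^{1/H}/\log R_2\to1$, the resulting chains have the required property.
\end{proof}

\section{Construction of the environment, invariance principle}\label{sec4}

Theorem \ref{T2} gives a sequence of chains with long jumps, which approximate $Z$ only on average over a finite range of scales. We now assemble them into one finite range medium. Put
$$
\tau(L)=L^{1/H}\quad\text{if }H<\tfrac12,\qquad\tau(L)=L^2e^{\sqrt{\log L}}\quad\text{if }H=\tfrac12 .
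$$
In both cases $\tau(L)/L^2$ is increasing and grows faster than any power of $\log L$. Call a pair of distinct sites an \emph{edge} if $|x-y|_1=1$ for $d\ge3$, and if $|x-y|_1\le3$ for $d=2$.

A \emph{tile of side $L$} is a translate of $Q=\{0,\dots,L-1\}^d$ with conductances in $[0,1]$ on its edges, positive for nearest neighbours, whose energy $\cE_Q$ satisfies
\begin{equation}\label{poin}
\sum_{Q}|u-\bar u|^2\le9\tau(L)\,\cE_Q(u),\qquad
\frac1{|\Sigma|}\sum_{\Sigma}|u-\bar u|^2\le(\log L)^{2d+1}L^{2-d}\,\cE_Q(u).
\end{equation}
Here $\Sigma=Q\cap\{x_1=0\}$ is the \emph{base}, and $\bar u$ is the mean of $u$ over $\Sigma$. A large cube with unit conductances is a tile, by the usual Poincar\'e and trace inequalities.

\medskip
\noindent{\it Composite tiles.} Let $\ell\ge2$, and let $q$ be symmetric rates on $\{0,\dots,\ell-1\}^d$ with sums at most two; $q=0$ is allowed. For large $L$ put
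$$
\delta=(\log L)^{-2},\qquad L'=[(1-\delta)L/\ell].
$$
Cut $\{0,\dots,L-1\}$ into consecutive intervals $I_{-1},I_0,\dots,I_{2\ell}$. The intervals $I_1,I_3,\dots,I_{2\ell-1}$ have length $L'$, and the lengths of the others differ by at most one. Their products divide $Q$ into boxes. In each box $Q_z=\prod_iI_{2z_i+1}$, $z\in\{0,\dots,\ell-1\}^d$, we place a tile of side $L'$, called a \emph{child}. The set $\{x_1\in I_{-1}\}$ is the \emph{plate}. The remaining boxes are \emph{corridor boxes}.

As in \cite[Section 4]{PZ}, the medium will have several fast components joined by weak links. We index these components by \emph{colours}: the symbol $*$ and the pairs $e=\{z,z'\}$ with $q(z,z')>0$. The colour $*$ is allowed in all corridor boxes. The colour $\{z,z'\}$ is allowed in the corridor boxes $\prod_iI_{j_i}$ with
$$
2\min(z_i,z_i')\le j_i\le2\max(z_i,z_i')+2\qquad\text{for all }i.
$$
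Since $d\ge2$, the boxes allowing a given colour are connected through faces.

Cut every interval into nearly equal pieces, one for each colour, and call products of pieces \emph{cells}. A cell has $d$ labels. In a corridor box that allows $e$, give the colour $e$ to all cells with at least $d-1$ labels equal to $e$. These cells form a cross joining all faces of the box, and crosses of the same colour in adjacent boxes match. For $d\ge3$ crosses of different colours are disjoint. For $d=2$ a cell may lie on two crosses, and we then divide its sites between the two colours in a chessboard pattern. Each remaining cell of the box receives, in turn, a colour of an already coloured cell of that box sharing a face with it. The plate receives the colour $*$.

Let $D_e$ be the set of sites of colour $e$. If $e=*$ or $z\in e$, let $\Gamma_{e,z}$ be the set of nearest neighbour edges parallel to the first axis that join the base of $Q_z$ to $D_e$. Put
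$$
\beta_{*,z}=\frac{L'^d}{\tau(L)},\qquad\beta_{\{z,z'\},z}=\frac{2q(z,z')L'^d}{\tau(L')}.
$$
Edges with both ends in the same $D_e$ get conductance one. Edges of $\Gamma_{e,z}$ get $\beta_{e,z}/|\Gamma_{e,z}|$. All other edges not inside a child get $e^{-L}$ if they join nearest neighbours, and zero otherwise. We call the result the \emph{composite with parameters $(\ell,q)$}.

\begin{proposition}\label{P3}
Fix $(\ell,q)$. For all large $L$ and any choice of the children, the composite is a tile. The total conductance of the edges leaving a child is at most $5L'^d/\tau(L')$. Let $\Pi u(z)$ be the mean of $u$ over the base of $Q_z$. There are weighted averages $\Pi u(e)$ of $u$ over $D_e$ such that
\begin{equation}\label{contact}
\sum_{e,z}\beta_{e,z}|\Pi u(z)-\Pi u(e)|^2\le(1+o(1))\,\cE_Q(u)\qquad\text{as }L\to\infty,
\end{equation}
uniformly in $u$ and in the children.
\end{proposition}

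\noindent{\it The hierarchy.} We give the tiles different sizes in different places. In this way the average over scales in Theorem \ref{T2} becomes an average over the starting point. Take $(\ell_n,q_n)$, $n\ge1$, from that theorem, with $\ell_n\ge2$. Put $K_0=1$ and choose integers
$$
M_n\ge2+n(\log\ell_n+\log K_{n-1}),\qquad K_n=4M_n\ell_n^2 .
$$
The \emph{parameters of rank $n$} are $(\ell_n,q_n)$, $(M_n,0)$ and $([\ell_n^{1+i/M_n}],0)$ for $0\le i<M_n$.

Choose integers $\Lambda_0<\Lambda_1<\dots$ inductively, and write $\Theta_n(i)=\Lambda_{n-1}\ell_n^{i+2}$. We require that $\Lambda_n\ge K_n\Theta_n(M_n)$. We also require that, for $L\ge\Lambda_{n-1}$ and all parameters of rank $n$:
\begin{itemize}
\item[--] the cube with unit conductances is a tile, and Proposition \ref{P3} holds with $o(1)\le1/n$;
\item[--] $L-\ell L'\le\min(L',2\delta L)$, so that in particular $L'\ge L/(2\ell)$;
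\item[--] $\tau(r)/\tau(L')$ and $(r/L')^{1/H}$ differ by a factor at most $1+1/n$ for $L'\le r\le L$.
\end{itemize}

We define a \emph{master tile of rank $n$} for each side $L\ge\Lambda_n$. For $n=0$ it has unit conductances. For $n\ge1$ it is built as follows.
\begin{itemize}
\item[--] The tile itself is a composite with parameters $(M_n,0)$.
\item[--] Its child with index $z$ is a composite with parameters $([\ell_n^{1+z_1/M_n}],0)$.
\item[--] The descendants of this child are composites with parameters $(\ell_n,q_n)$ as long as their side is at least $\Theta_n(z_2)$. We call them \emph{working tiles of rank $n$}.
\item[--] The first descendants with side less than $\Theta_n(z_2)$ are master tiles of rank $n-1$.
\end{itemize}
The largest working tiles have side at least $L/K_n\ge\Theta_n(M_n)$. The masters of rank $n-1$ have side at least $\Theta_n(z_2)/(2\ell_n)\ge\Lambda_{n-1}$. So the definition is consistent.

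The children of a composite cover all but a fraction $2d\delta$ of it. Along a chain of nested tiles with sides at least $\Lambda$, the numbers $\delta$ sum to at most $C/\log\Lambda$, because the side is at least halved at each step. Hence the masters of rank $j$ cover all but a fraction $C/\log\Lambda_j$ of any master of higher rank.

\medskip
\noindent{\it The environment.} Repeat the master of rank $n$ and side $\Lambda_n$ periodically, with no edges between the copies, and apply a uniform random shift. For every $j$, mark each site with the side of the master of rank $j$ containing it and with its position in that master, or with a blank if there is none. For fixed $j$ the marks belong to a finite set independent of $n$.

A weak limit point as $n\to\infty$ is a stationary law of marked conductances. Under it, the events that the origin lies in a master of rank $j$ increase with $j$, and their union has probability one. The same is true for almost every ergodic component. We fix one such component and denote its conductances by $c$.

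By stationarity, the position of the origin in its master of rank $j$ is uniform, given the side of this master. In particular, almost surely every edge lies inside some master, so all nearest neighbour conductances are positive. We define
$$
p(x,y)=\frac{c(x,y)}{24d}\quad(x\ne y),\qquad p(x,x)=1-\sum_{y\ne x}p(x,y)\ge\frac12 .
$$
This is an ergodic environment with the range stated in Theorem \ref{T1}.

\begin{lemma}\label{L2}
As $r\to\infty$, with probability tending to one the origin lies in a working tile $Q$ with $L'<r\le L$. Its position in $Q$ is uniform, and the rank $\nu$ of $Q$ tends to infinity. On an extended probability space there is a variable $U$, uniform on $[0,1]$ and independent of $\nu$, such that $\log(r/L')-U\log\ell_\nu\to0$ in probability.
\end{lemma}

\begin{proof}
Define $n$ by $\Lambda_{n-1}/K_{n-1}\le r<\Lambda_n/K_n$. With probability tending to one the origin lies in a master of rank $n-2$, and hence in all the tiles above it. Let $z$ be the index of the child of the master of rank $n$ that contains the origin. This index is uniform.

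If $\Theta_n(z_2)\le r$, then $r$ lies in the range of sides covered by the working tiles of rank $n$, and $\nu=n$. If $\Theta_n(z_2)\ge2\ell_nK_{n-1}r$, then the master of rank $n-1$ has side at least $K_{n-1}r$, while $r\ge\Theta_{n-1}(M_{n-1})$. In this case $\nu=n-1$, whichever child of that master contains the origin. The number of remaining values of $z_2$ is $O(1+\log K_{n-1})=o(M_n)$.

In either case let $\widetilde L$ be the side of the master of rank $\nu$, and let $i$ be the first coordinate of the index of its child containing the origin. Given the case and $\widetilde L$, the index $i$ is uniform on $\{0,\dots,M_\nu-1\}$. Since $\ell_\nu\to\infty$ and the numbers $\delta$ sum to $o(1)$,
$$
\log\frac r{L'}\equiv\log\frac{rM_\nu}{\widetilde L}+\frac i{M_\nu}\log\ell_\nu+o(1)\pmod{\log\ell_\nu}.
$$
The left-hand side belongs to $(0,\log\ell_\nu+o(1)]$. Adding to $i$ an independent variable uniform on $[0,1]$ changes the right-hand side by at most $M_\nu^{-1}\log\ell_\nu=o(1)$ and makes its main term uniform modulo $\log\ell_\nu$. This gives $U$, after a modification on an event of vanishing probability.
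\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}, b)$\Rightarrow$a)]
Let $X^c(s)=\widehat X(24d\,s)$ be the walk with jump rates $c$, and put $t=\tau(r)$. We first show that
\begin{equation}\label{main}
r^{-1}X^c(t\,\cdot)\lto Z\qquad\text{as }r\to\infty .
\end{equation}
Take $Q$ from Lemma \ref{L2} and write $(\ell,q)=(\ell_\nu,q_\nu)$. Discarding an event of vanishing probability, we may assume that $L'/r\to0$ and $r/L\to0$ uniformly.

Step 1. The tile $Q$ is a child of a composite, and the starting point is uniform in $Q$. By Proposition \ref{P3}, the walk leaves $Q$ before time $St$ with probability at most $5S\tau(r)/\tau(L)\to0$. We may therefore replace it by the chain on $V'=Q$ with masses $L^{-d}$ and conductances $tL^{-d}c$.

Step 2. Let $\cN$ be the following network. Its vertices are the indices $z$, of mass $\ell^{-d}$, and the colours, of mass zero. Its conductances are $tL^{-d}\beta_{e,z}$, and its positions are
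$$
\phi(z)=\frac{L'z}r,\qquad\phi(\{z,z'\})=\frac{L'(z+z')}{2r},\qquad\phi(*)=0 .
$$
The vertex $*$ is visited at rate at most $t/\tau(L)\to0$. Until such a visit, the reduced chain has the rates
$$
\Big(\frac{\ell L'}L\Big)^d\frac t{\tau(L')}\,q(z,z')=(1+o(1))\Big(\frac r{L'}\Big)^{1/H}q(z,z').
$$
By Lemma \ref{L2} and Theorem \ref{T2}, the process of the reduced network converges to $Z$. The vertices $\{z,z'\}$ do not spoil $C$-tightness. Indeed, the first visit to such a vertex with $|\phi(z)-\phi(z')|>\eps$ produces, with probability $\frac12$, a jump of the reduced process longer than $\eps$. Thus $Y\lto Z$.

Step 3. Define $\iota=z$ on $Q_z$ and $\iota=e$ on $D_e$. Let $\cN'$ be the chain from Step 1 with positions $\phi\circ\iota$. Take $\Pi$ from Proposition \ref{P3}. Let $\gamma$ couple a site of $Q_z$ with $z$, and a coloured site with an independent uniform index.

The first inequality in \eqref{C1} is \eqref{contact}. Applying \eqref{poin} to the children, and noting that $u\circ\iota$ is constant on each $Q_z$ and each $D_e$, we also get
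$$
\Delta(\Pi u',u')\le\frac{9\tau(L')}{\tau(r)}\,\cE'(u')+8d\delta,\qquad
\cE'(u\circ\iota)\le\cE(u)+4d\,\tau(L)e^{-L}.
$$
The left-hand side of \eqref{C3} is at most $2d\delta$. By Proposition \ref{P2}, $Y'\lto Z$.

Step 4. We return to the true position. On $Q_z$ we have $|x/r-\phi(z)|\le CL'/r\to0$, and at any given time the walk is in a child with probability tending to one. This proves the convergence at exponential times in \eqref{main}.

Suppose that $Z$ is continuous. With probability tending to one, the walk starts in a child and, up to time $St$, uses no edge of conductance $e^{-L}$ and no edge of $\bigcup_z\Gamma_{*,z}$. It then enters $D_{\{z,z'\}}$ only from $Q_z$ or $Q_{z'}$. At that moment $Y'$ jumps by $L'|z-z'|/(2r)$, and all these jumps are uniformly small because $Y'$ is $C$-tight. On $D_{\{z,z'\}}$ we have $|x/r-\phi(\iota x)|\le CL'|z-z'|/r$. Hence $Y'$ and the rescaled walk are locally uniformly close, and \eqref{main} is proved.

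Step 5. Consider the characteristic functions \eqref{char} of the rescaled walk as functions of $(s_1,\dots,s_n)\in(0,\infty)^n$. They are bounded by one. By the spectral theorem, their derivatives in $s_j$ are bounded by $1/s_j$. By \eqref{main}, their Laplace transforms converge to that of the corresponding continuous function for $Z$. Therefore they converge pointwise, and the finite dimensional distributions converge.

Since $p(x,x)\ge\frac12$, we have $0\le T_\xi\le I$. So $\|T_\xi^j-e^{-j(I-T_\xi)}\|\to0$ as $j\to\infty$, uniformly in $\xi$. This gives \eqref{lim} with $a(\lambda)=\tau^{-1}(\lambda/(24d))$ for large $\lambda$. If $Z$ is continuous, $C$-tightness passes from $\widehat X$ to $X$ by the law of large numbers for $N$, and the convergence holds in $D[0,\infty)$. For $H<\frac12$ we obtain $a(\lambda)=\lambda^H$ by applying the construction to $(24d)^HZ$. Theorem \ref{T1} is proved.
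\end{proof}

\section{Examples. Dependence on the dimension}

\begin{corollary}
Let $d\ge2$. The laws of the scaling limits in $\Z^d$ with a given index $H$ form a convex set, which is closed among admissible laws under finite dimensional convergence. If $W$ is a Brownian motion in $\R^d$ and $\mathsf A$ is an independent random matrix with $\Pr(\mathsf A\ne0)>0$, then $\mathsf AW$ is the limit in $D[0,\infty)$ of an irreducible walk in an ergodic environment.
\end{corollary}

\begin{proof}
For a mixture, include the label of the component in $k$; the function $J$ is then averaged. Closedness follows from Proposition \ref{P1}. For $\mathsf AW$, take $k(t)=\mathsf A$ and use Remark \ref{R1}.
\end{proof}

By \cite{DFGW}, a non-Gaussian mixture of this kind cannot occur with $a(\lambda)=\sqrt\lambda$ in an ergodic irreducible environment. So some slowly varying correction is unavoidable when $H=\frac12$.

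In the next example the condition \eqref{info} can be decided exactly. Let $B(x)$, $x\in\R$, be a two-sided fractional Brownian motion of index $\alpha\in(0,1)$, with independent coordinates in $\R^j\subset\R^d$, $1\le j\le d$. Let $W$ be an independent real Brownian motion. For $\alpha=\frac12$ and $j=1$, the process $B(W(t))$ is the iterated Brownian motion of \cite{Bu}.

\begin{theorem}\label{T3}
Let $d\ge2$. The process $Z(t)=B(W(t))$ is a scaling limit in $\Z^d$ if and only if $\alpha\ge1/d$.
\end{theorem}

\begin{proof}
Here $H=\alpha/2$. Put $B_x=B(x+\cdot)-B(x)$. Then $(Z(t),B_{W(t)})$ is a Markov extension, and $J(s,t)\le I(W(s);W(t))=\frac12\log\frac t{t-s}$. This proves the sufficiency. For the necessity we show that \emph{every} Markov extension satisfies $J(s,t)\ge\frac12\log\frac t{t-s}$. Write $[B]$ for the class of $B$ modulo the reflection $x\mapsto-x$.

Step 1. {\it The path $Z$ determines $[B]$.} For $\alpha=\frac12$ this is due to Burdzy \cite{Bu}. Let $\mathcal M$ be the set of points of local maximum of the first coordinate $B^1$. A continuous Gaussian process with non-degenerate increments almost surely has a unique maximizer on a given compact set \cite[Lemma 2.6]{KP}. Applying this to unions of two rational intervals, we see that $\mathcal M$ is countable and that $B^1$ is injective on $\mathcal M$.

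By the law of the iterated logarithm, a given point is almost surely not a one-sided local extremum of $B^1$. Hence $B^1$ is nowhere monotone and $\mathcal M$ is dense. Also, none of the countably many local extreme values of $W$ is a one-sided local maximum point of $B^1$. It follows that $t>0$ is a time of local maximum of $Z^1$ if and only if $W(t)\in\mathcal M$.

Grouping these times by the value of $Z^1$, we recover the sets $\{t>0:W(t)=x\}$, $x\in\mathcal M$. The successive passage times from $x$ to $y$ are independent copies of $|x-y|^2$ times a fixed positive variable, so they determine $|x-y|$. Thus $W$ is determined up to an isometry of $\R$ on a dense set of times. By continuity, and since $W(0)=0$, it is determined up to sign. As $W$ visits every point, $[B]=F(Z)$ almost surely for some map $F$, which can be taken measurable by Lusin's separation theorem.

Step 2. {\it The map $x\mapsto[B_x]$ is almost surely injective.} Let $x\ne y$. If $B_x=B_y$, then $B$ has periodic increments, and is periodic because it grows sublinearly. If $B_x=B_y(-\,\cdot)$, evaluation at $y-x$ gives $B(x)=B(y)$, so $B$ is symmetric about $(x+y)/2$. Both conclusions contradict the injectivity of $B^1$ on $\mathcal M$.

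Step 3. Let $(Z,k)$ be any Markov extension. Continue it to negative times by stationarity, and put $Z_\pm(t)=Z(\pm t)$, $t\ge0$. Given $k(0)$, the paths $Z_+$ and $Z_-$ are independent and identically distributed. Their joint law is fixed by the stationarity of increments, so it is the one obtained from $B$ and a two-sided $W$. In particular $\zeta(0):=F(Z_+)$ equals $F(Z_-)$, and is therefore a function of $k(0)$. The paths $Z_\pm$ are also independent and identically distributed given $\zeta(0)$. For every bounded real functional $f$ we obtain
$$
\E\big(\E[f(Z_+)|k(0)]^2\big)=\E f(Z_+)f(Z_-)=\E\big(\E[f(Z_+)|\zeta(0)]^2\big).
$$
Hence the conditional laws of $Z_+$ given $k(0)$ and given $\zeta(0)$ coincide. The variable $\zeta(t)=F(Z(t+\cdot)-Z(t))$ is a function of $k(t)$, and also a function of $Z_+$. By the data processing inequality and Step 2,
$$
J(s,t)\ge I\big(\zeta(s);\zeta(t)\,|\,k(0)\big)=I\big([B_{W(s)}];[B_{W(t)}]\,\big|\,B\big)=\tfrac12\log\frac t{t-s}.
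$$
So \eqref{info} forces $d\alpha\ge1$.
\end{proof}

\section*{Appendix: proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{P1}]
Step 1. Let $k_n$ take values in $\cK_n$. Fix versions of the transition kernels and put
$$
T^n_{t,\xi}f(k)=\E\big[e^{i\xi\cdot Z_n(t)}f(k_n(t))\,\big|\,k_n(0)=k\big].
$$
By reversibility these operators form, for each $\xi$, a semigroup of self-adjoint contractions in $L^2$. Embed $\R^d$ in the torus $\mathbb G=(\R/2\pi\Z)^{2d}$ by the injective homomorphism $x\mapsto(x,\sqrt2x)$. The characters of $\mathbb G$ become the functions $\chi_\xi(x)=e^{i\xi\cdot x}$ with $\xi\in(\Z+\sqrt2\Z)^d$.

Let $\mathcal A$ be the countable set of formal expressions obtained from the constants in $\mathbb Q+i\mathbb Q$ by sums, products, conjugation and the symbols $T_{t,\xi}$, with such $\xi$ and rational $t>0$. Each $f\in\mathcal A$ defines a function $f_n$ on $\cK_n$, bounded uniformly in $n$. So $\kappa_n(k)=(f_n(k))_{f\in\mathcal A}$ takes values in a fixed countable product of discs. Let $\cK$ be the closure of the union of the images of the maps $\kappa_n$. It is compact and metrizable. The coordinates $f\in\mathcal A$ respect the algebraic operations on $\cK$, so they are dense in $C(\cK)$ by the Stone--Weierstrass theorem.

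For $\kappa=\kappa_n(k)$, let $P_t(\kappa,\cdot)$ be the law of $(Z_n(t),\kappa_n(k_n(t)))$ in $\mathbb G\times\cK$ given $k_n(0)=k$. Then
$$
\int\chi_\xi\otimes f\ dP_t(\kappa,\cdot)=(T_{t,\xi}f)(\kappa),
$$
and the right-hand side is a coordinate of $\kappa$. Therefore $P_t(\kappa,\cdot)$ depends only on $\kappa$ and extends to a weakly continuous kernel on $\cK$. At rational times all the processes $(Z_n,\kappa_n(k_n))$ have these same transition kernels. Only their initial laws $\pi_n$ differ.

Step 2. Pass to a subsequence with $\pi_n\to\pi$. The processes then converge in $\mathbb G\times\cK$, at rational times, to the process with kernels $P_t$ and initial law $\pi$. The first components are tight in $\R^d$, so the convergence also holds in $\R^d\times\cK$, and the limit has the form $(Z,k)$. Stationarity and reversibility pass to the limit.

Let $j(\kappa)$ be the mutual information between the states at times $s$ and $t$ of the process started from $\kappa$. It is lower semicontinuous in $\kappa$. By the data processing inequality,
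$$
J(s,t)=\int j\,d\pi\le\liminf\int j\,d\pi_n\le\limsup J_n(s,t).
$$

Step 3. It remains to pass to real times. For $f=T_{s,\xi}g$ the spectral theorem gives
$$
\E\big|e^{i\xi\cdot Z_n(t)}f_n(k_n(t))-f_n(k_n(0))\big|^2=2\langle f_n,(I-T^n_{t,\xi})f_n\rangle\le\frac{2t}s\sup|g_n|^2 .
$$
Let $n\to\infty$ and use the continuity of $Z$. We find that $f(k(t))\to f(k(0))$ in probability as $t\to0$. The same then holds for sums, products and conjugates, and so for all $f\in\mathcal A$. By stationarity $k$ is uniformly continuous in probability, and it extends to all $t\ge0$.

Stationarity and reversibility persist. The Markov property extends to real $s$ by the continuity of the kernels. It then extends to real $t$, because the relevant conditional expectations of continuous functions are $L^1$ limits of functions of $k(s)$. The bound on $J$ extends by lower semicontinuity and Fatou's lemma.
\end{proof}

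\begin{proof}[Proof of Proposition \ref{P2}]
Step 1. Let $\sigma$ be exponential with a fixed mean $\vartheta$, let $O\subset V$, and let $|f|\le1$. Put
$$
R^Of(v)=\E_v\big[f(v(\sigma));\ O\text{ is not visited up to time }\sigma\big],
$$
with the value zero on connected components without mass. By the first step equations, $g=R^Of$ minimizes
$$
\Phi(u)=\vartheta\,\cE(u)+\|u-f\|_{L^2(m)}^2
$$
among the functions vanishing on $O$. Thus $|g|\le1$, $\vartheta\cE(g)\le\Phi(0)\le1$, and $\|u-g\|^2_{L^2(m)}\le\Phi(u)-\Phi(g)$ for every such $u$.

Let $O$ and $f$ depend only on $\cN$. Suppose that $|f'|\le1$ and $\E\Delta(f,f')\to0$. Define $g'$ and $\Phi'$ on $\cN'$ using $f'$ and $\iota^{-1}O$. We claim that $\E\Delta(g,g')\to0$.

Below, $o(1)$ denotes a variable tending to zero in $L^1$. For functions bounded by one,
$$
\big|\,\|u-f\|_{L^2(m)}^2-\|u'-f'\|_{L^2(m')}^2\big|\le4\Delta(u,u')^{1/2}+4\Delta(f,f')^{1/2}.
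$$
The function $g\circ\iota$ vanishes on $\iota^{-1}O$, and $\Pi(g\circ\iota)=g$. So \eqref{C1} and \eqref{C2} give
$$
\Phi'(g')\le\Phi'(g\circ\iota)\le\Phi(g)+o(1).
$$
The function $\Pi g'$ vanishes on $O$, and \eqref{C1} gives $\Delta(\Pi g',g')=o(1)$ and $\Phi(\Pi g')\le\Phi'(g')+o(1)$. Hence $\|\Pi g'-g\|^2_{L^2(m)}=o(1)$, and the claim follows.

Let $\varphi_0,\dots,\varphi_n$ be uniformly continuous functions on $\R^d$ bounded by one. By \eqref{C3}, $\E\Delta(\varphi_i\circ\phi,\varphi_i\circ\phi')\to0$. Applying the claim $n$ times, we see that the quantity
\begin{equation}\label{prod}
\E\int(\varphi_0\circ\phi)\,R^{O_1}\Big((\varphi_1\circ\phi)\cdots R^{O_n}(\varphi_n\circ\phi)\Big)\,dm
\end{equation}
and its analogue for $\cN'$ have a difference tending to zero. Here each operator may have its own $\vartheta$. With $O_i=\emptyset$ and exponentials $\varphi_i$, these are the characteristic functions at exponential times. This proves the first condition in $Y'\lto Z$.

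Step 2. Let all $n$ gaps have rate $n$. Denote by $\Omega_{n,\eps}(Y)$ the probability that $Y$ oscillates by more than $\eps$ on one of the intervals $[\sigma_{i-1},\sigma_i]$, $i\le n$. For fixed $n$ the smallest gap is positive, while as $n\to\infty$ the largest gap tends to zero and $\sigma_n\to1$. By stationarity, $C$-tightness is therefore equivalent to
$$
\lim_n\limsup_j\Omega_{n,\eps}(Y_j)=0\qquad\text{for all }\eps>0.
$$

Take a finite continuous partition of unity $\{\psi_a\}$ on $\R/2\pi\Z$, with $\psi_a$ supported within distance $\frac14$ of the point $a$. For $\xi\in\R^d$, let $O_a$ be the set of vertices for which $\xi\cdot\phi(v)$ is farther than $\frac12$ from $a$ on this circle. Put
$$
w(\xi)=\sum_{a_1,\dots,a_n}\E\prod_{i=1}^n\psi_{a_i}\big(\xi\cdot\phi(v(\sigma_{i-1}))\big)\,
\mathbf 1\{O_{a_i}\text{ is not visited during }[\sigma_{i-1},\sigma_i]\},
$$
and define $w'(\xi)$ in the same way for $\cN'$. Each term has the form \eqref{prod}, so $w(\xi)-w'(\xi)\to0$.

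Let $\xi$ be uniform in the ball of radius $1/(4\eps)$. Then $w(\xi)\ge1-\Omega_{n,\eps}(Y)$. On the other hand, there is $C=C(d)$ such that, whenever $|x|\ge C\eps$, the distance from $\xi\cdot x$ to $2\pi\Z$ exceeds one with probability at least $\frac12$. Indeed, this probability tends to $1-1/\pi$ as $|x|/\eps\to\infty$. If this happens for the difference $x$ of two positions visited in one interval, all the products in $w'$ vanish. So the mean of $w'(\xi)$ is at most $1-\frac12\Omega_{n,C\eps}(Y')$. We obtain
$$
\Omega_{n,C\eps}(Y')\le2\,\Omega_{n,\eps}(Y)+o(1),
$$
which proves the second condition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Constants $C$ depend on $d,H,\ell,q$. We write $\cE=\cE_Q(u)$ and
$$
\varkappa=(\log L)^{2d+1}L^2/\tau(L),
$$
so that $\varkappa\to0$. The cross of colour $e$ in the box adjacent to the base of $Q_z$ shows that $|\Gamma_{e,z}|\ge L^{d-1}/C$. All the $\beta_{e,z}$ lie between $C^{-1}L^d/\tau(L)$ and $CL^d/\tau(L)$. Hence the conductances are at most one for large $L$. The total conductance leaving a child is at most
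$$
\frac{L'^d}{\tau(L)}+\frac{4L'^d}{\tau(L')}+2dL^{d-1}e^{-L}\le\frac{5L'^d}{\tau(L')},
$$
since $\tau(L')\le\tau(L)/4$.

Step 1. Let $\widehat D_e$ be the union of the cells meeting $D_e$. It consists of at most $C$ cells, connected through whole faces, with sides between $\delta L/C$ and $L$. For $d\ge3$ it equals $D_e$. For $d=2$ we extend $u|_{D_e}$ to $\widehat D_e$ by giving each missing site the value at a neighbour of colour $e$ in the same cell. The values at adjacent sites then come from sites of $D_e$ at distance at most three. In both cases we obtain a function $u_e$ on $\widehat D_e$ whose nearest neighbour energy is at most $C\cE$. Let $\Pi u(e)$ be its mean.

Apply the Poincar\'e inequality to each cell and to each union of two adjacent cells, and chain the estimates. For every cell $S$ of $\widehat D_e$ this gives
\begin{equation}\label{cell}
\frac1{|S|}\sum_S|u_e-\Pi u(e)|^2\le C\delta^{-d}L^{2-d}\cE=C(\log L)^{2d}L^{2-d}\cE .
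\end{equation}
Summation along the lines normal to a face shows that the mean over a face of a cell $S$ is at most twice the mean over $S$ plus $CL^2\cE/|S|$. So \eqref{cell} holds for faces as well. The base of $Q$ is a union of faces of cells of the plate. This proves the second inequality in \eqref{poin} for large $L$, and also
\begin{equation}\label{base}
L^d|\bar u-\Pi u(*)|^2\le C\varkappa\,\tau(L)\cE .
\end{equation}

Step 2. Consider the edges of $\Gamma_{e,z}$. By \eqref{cell}, the mean of $|u-\Pi u(e)|^2$ over their ends in $D_e$ is at most $C(\log L)^{2d+1}L^{2-d}\cE$. By \eqref{poin} for the child, the same bound holds for the mean of $|u-\Pi u(z)|^2$ over their ends in $Q_z$. Let $\cE_{e,z}$ be the part of $\cE$ carried by $\Gamma_{e,z}$. Minkowski's inequality gives
$$
\beta_{e,z}^{1/2}|\Pi u(z)-\Pi u(e)|\le\cE_{e,z}^{1/2}+C(\varkappa\cE)^{1/2}.
$$
There are at most $C$ pairs $(e,z)$, and $\sum\cE_{e,z}\le\cE$. This proves \eqref{contact}.

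Step 3. By \eqref{poin} for the children, and by the terms with $e=*$ in \eqref{contact},
\begin{align*}
\Big(\sum_z\sum_{Q_z}|u-\Pi u(*)|^2\Big)^{1/2}
&\le\big(9\tau(L')\cE\big)^{1/2}+\Big(L'^d\sum_z|\Pi u(z)-\Pi u(*)|^2\Big)^{1/2}\\
&\le\big(\tfrac32+1+o(1)\big)\big(\tau(L)\cE\big)^{1/2}.
\end{align*}
By \eqref{contact} we also have $|\Pi u(e)-\Pi u(*)|^2\le C\tau(L)L^{-d}\cE$. Since $|D_e|\le C\delta L^d$, this and \eqref{cell} give
$$
\sum_e\sum_{D_e}|u-\Pi u(*)|^2\le C(\varkappa+\delta)\,\tau(L)\cE .
$$
Together with \eqref{base} we obtain $\sum_Q|u-\bar u|^2\le(\frac52+o(1))^2\tau(L)\cE$. For large $L$ this is the first inequality in \eqref{poin}, and Proposition \ref{P3} is proved.
\end{proof}

\end{document}
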